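\documentclass[11pt]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools, enumitem}
\usepackage[mathscr]{euscript}
\usepackage[hidelinks]{hyperref}

\newcommand\cA{\mathscr{A}}
\newcommand\cE{\mathscr{E}}
\newcommand\cF{\mathscr{F}}
\newcommand\cG{\mathscr{G}}
\newcommand\cH{\mathscr{H}}
\newcommand\cK{\mathscr{K}}
\newcommand\cN{\mathscr{N}}
\newcommand\cO{\mathscr{O}}
\newcommand\cQ{\mathscr{Q}}
\newcommand\cR{\mathscr{R}}
\newcommand\cS{\mathscr{S}}
\newcommand\cT{\mathscr{T}}
\newcommand\cY{\mathscr{Y}}
\def\bC{\mathbf{C}}
\def\bJ{\mathbf{J}}
\def\bL{\mathbf{L}}
\def\bN{\mathbf{N}}
\def\bQ{\mathbf{Q}}
\def\bR{\mathbf{R}}
\def\bZ{\mathbf{Z}}
\newcommand\fra{\mathfrak{a}}
\newcommand\frg{\mathfrak{g}}
\newcommand\frl{\mathfrak{l}}
\newcommand\frn{\mathfrak{n}}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
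\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Loc}{Loc}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Shv}{Shv}
\DeclareMathOperator{\Sph}{Sph}
\DeclareMathOperator{\Nilp}{Nilp}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\QCoh}{QCoh}
\DeclareMathOperator{\IndCoh}{IndCoh}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\Mod}{Mod}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\val}{val}
\newcommand\Wh{\mathrm{Wh}}
\newcommand\aff{\mathrm{aff}}

\numberwithin{equation}{section}

\title{Betti geometric Langlands with modular coefficients}
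\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Betti geometric Langlands equivalence with coefficients in any field of sufficiently large characteristic, for every curve and every reductive group with connected center. The main step calculates all maps between Hecke translates of the Whittaker sheaf over $\bZ[1/n]$. We reduce it to the known case of characteristic zero, using the universal monodromic big tilting sheaf and a convexity property of Hecke correspondences.
\end{abstract}

\maketitle

\section{Introduction}

Let $X$ be a connected smooth projective complex curve of genus $g$, and $G$ a complex reductive group whose center is connected. Let $\check{G}$ be the dual group, split over $\bZ$. Write $\Bun_G$ for the stack of $G$-bundles on $X$, and $\Loc$ for the derived stack of Betti $\check{G}$-local systems.

The Betti form of geometric Langlands, proposed by Ben-Zvi and Nadler \cite{BZN}, compares sheaves on $\Bun_G$ having nilpotent singular support with coherent sheaves on $\Loc$. Both sides make sense with arbitrary coefficients. In characteristic zero the equivalence is a theorem of Gaitsgory, Raskin and their collaborators \cite{GLC}. Their proof passes through D-modules and Kac--Moody representations, which are unavailable for modular coefficients.

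The local theory has no such restriction. Taylor \cite{Tay} averaged a Whittaker sheaf to obtain the universal monodromic big tilting sheaf $\Xi$, and proved Soergel's Endomorphismensatz and Struktursatz for it over any field. Dhillon and Taylor \cite{DT1, DT2} went on to prove tame local Betti Langlands over $\bZ$. We use these local results to prove a global one.

\subsection{Modular geometric Langlands}
For a field $k$, let $\IndCoh_{\Nilp}(\Loc_k)$ be the ind-completion of the category of bounded coherent complexes whose singular support, in the sense of \cite{AG}, is nilpotent.

\begin{theorem}\label{main}
There is an integer $n \geq 1$, depending on $G$ and $X$, such that for every field $k$ in which $n$ is invertible there is an equivalence \[\Shv_{\Nilp}(\Bun_G, k) \simeq \IndCoh_{\Nilp}(\Loc_k).\] It is linear for the spectral action, and sends the Whittaker sheaf to the structure sheaf.
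\end{theorem}

Modular Hecke eigensheaves for $\mathrm{GL}_r$ and irreducible local systems go back to Gaitsgory's work on de Jong's conjecture \cite{Gai07}. We know of no earlier case of the modular equivalence with $G$ nonabelian and $g \geq 1$. Our proof takes \cite{GLC} as an input. It gives no bound on $n$, and it leaves the remaining finitely many characteristics open.

\subsection{Globalizing Soergel's Endomorphismensatz}
The Whittaker sheaf $\Wh$ on $\Bun_G$ is the global counterpart of $\Xi$. Write $V * -$ for the Hecke functor attached to a representation $V$ of $\check{G}$ at a fixed point $x \in X$.

\begin{theorem}\label{End}
There is an integer $n \geq 1$ such that, over $\bZ[1/n]$, the spectral action induces isomorphisms $\Gamma(\Loc, V \otimes \cO) \simeq \Hom(\Wh, V * \Wh)$ for all $V$.
\end{theorem}

In particular, acting on $\Wh$ by a skyscraper sheaf gives a nonzero Hecke eigensheaf for every $\check{G}(k)$-local system, reducible or not.

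The content of both theorems is that a single $n$ works. The stack $\Bun_G$ has infinitely many Harder--Narasimhan strata, and each $V$ could a priori contribute new bad primes. Moreover, for any fixed prime, representations of large highest weight do not behave as they do in characteristic zero.

\subsection{Proof outline}
We first show that Hom complexes between compact objects are finite over the excursion algebra. This proves Theorem \ref{End} for any finite list of representations.

To treat all representations, add Iwahori level structure at $x$. After convolving by $\Xi$, the Hecke functor for the dual Weyl module $V_\lambda$ becomes convolution by the costandard sheaf $\nabla_\lambda$. Choose finitely many generators for the ring of covariants on $\Loc$. If their Koszul complex is acyclic in all large degrees $\lambda$, then Theorem \ref{End} follows by induction on $\lambda$. The Koszul complex gives a sheaf $\cF$, and acyclicity follows once $\nabla_\lambda * \cF$ lives far out in the unstable locus. Over $\bQ$ this is a consequence of \cite{GLC}.

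The key point, Theorem \ref{Convex}, is that costandard convolution never brings such a sheaf back. The reason is that instability behaves like a convex function along a straight line in the affine apartment. So finitely many $\lambda$ certify the vanishing for all larger ones, and the vanishing spreads out from $\bQ$ to $\bZ[1/n]$.

Finally we pass from Hecke translates of $\Wh$ to all compact objects, using an estimate from Artin vanishing that is uniform in $V$.

The rule for crossing a wall in Theorem \ref{Convex} is the one behind folded alcove walks \cite{Ram}, and its use to certify finite generation resembles \cite{BS}. Cohomological estimates are also used to pass from a tempered equivalence to a full one in \cite{GLC} and \cite{DT2}.

\section{The Langlands functor}\label{Setup}
Here we define the functor with integral coefficients and state the theorem in characteristic zero.

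Categories are stable $\infty$-categories and functors are derived. Sheaves are taken in the analytic topology, with no finiteness condition on stalks. A sheaf \emph{vanishes} on a subset if its $*$-stalks there are zero, and is \emph{concentrated} on a subset if it vanishes on the complement. Angle brackets $\langle - \rangle$ denote the thick subcategory generated by a collection of objects.

\subsection{Spreading out}
Unless stated otherwise, the coefficient ring is $\bZ' \coloneqq \bZ[1/n]$. A statement holds \emph{generically} if it holds after replacing $n$ by a multiple. We will make only finitely many such replacements.

Let $\cA \coloneqq \Shv_{\Nilp}(\Bun_G, \bZ')$. It is closed under limits and colimits, and its objects are locally constant along a fixed locally finite algebraic stratification. So the stalk at a bundle $E$ is corepresented by an object $P_E$ in the subcategory $\cA^c$ of compact objects, and these generate $\cA$. The formation of $\cA$ commutes with extension of coefficients.

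For compact objects, coherent complexes, and constructible complexes on stacks of finite type, each group $\Hom^i$ commutes with inverting integers. Therefore if such an object vanishes over $\bQ$, or lies over $\bQ$ in the thick subcategory generated by some others, then the same holds generically.

\subsection{The spectral action}
Let $\cR$ be the ind-completion of $\Perf(B\check{G})$. The letter $V$ always denotes a representation that is finite free over $\bZ'$, and $\cS_V$ is its Satake sheaf \cite{MV} on the affine Grassmannian $\Gr$. The dual Weyl modules $V_\lambda$ generate $\cR$, and so do their duals.

Nadler and Yun \cite{NY} prove that Hecke functors preserve nilpotent singular support, and that on $\cA$ they are locally constant in the point of $X$. Together with fusion, this gives an action on $\cA$ of the factorization homology $\cQ \coloneqq \int_X \cR$. See Section X.3 of \cite{FS} for this formalism with integral coefficients. We normalize the action as in \cite{GLC}, choosing a square root of the canonical bundle.

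Set \[A_0 \coloneqq \cO(\check{G}^{2g}) \quad \text{and} \quad A \coloneqq A_0 \otimes_{\cO(\check{G})} \bZ',\] using the product of commutators and the identity element. These are commutative algebras in $\cR$. Since $\int_{S^1} \cR \simeq \cR \otimes_{\cR \otimes \cR} \cR \simeq \Mod_{\cO(\check{G})}(\cR)$, the usual cell structure on $X$ based at $x$ gives \[\cQ \simeq \Mod_A(\cR).\] We write $\cO$ for the unit of $\cQ$.

Over $\bQ$, the skyscraper at $1 \in \check{G}$ has a finite resolution by summands of modules $V \otimes \cO(\check{G})$. So the same holds generically, and we assume from now on that \beq \label{Afinite} A \in \langle V_\mu \otimes A_0 \rangle \subset \Mod_{A_0}(\cR).\eeq In particular $A$ is bounded, and it is the ring of functions on the framed derived scheme $\Loc^\square$, whose quotient by $\check{G}$ is $\Loc$. Bounded below objects of $\cR$ and of $\QCoh(B\check{G})$ are the same. Thus $\Coh(\Loc)$ is a full subcategory of $\cQ$.

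Invariant rings and modules of covariants are finitely generated over $\bZ'$ by \cite{Ses}. Fix a polynomial ring $S$ surjecting onto $A_0^{\check{G}}$. Then $\cQ$ and $\cA$ are $S$-linear, so every object of $\cA$ is a sheaf of $S$-modules. A sheaf of $S$-modules is \emph{$S$-constructible} if it is locally constant along an algebraic stratification and has perfect stalks.

\begin{lemma}\label{Good}
For $\cE \in \cQ$ compact, the complexes $\Hom(\cO, V_\lambda \otimes \cE)$ are perfect over $S$, and lie in a range of degrees independent of $\lambda$.
\end{lemma}
\begin{proof}
By \eqref{Afinite} it suffices to consider $\Gamma(B\check{G}, V_\lambda \otimes V_\mu \otimes A_0)$. This module has a good filtration, so it has no higher cohomology \cite{Jan}. Its invariants are finitely generated over the regular ring $S$.
\end{proof}

\subsection{Characteristic zero}
By \cite{NT}, the Whittaker functional is a shift of the microstalk at the point where the Kostant section meets the global nilpotent cone. Let $\Wh \in \cA^c$ corepresent this shifted microstalk. It lives on one connected component of $\Bun_G$.

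\begin{definition}
Define the Langlands functor $\bL: \cA \rightarrow \cQ$ as the right adjoint of $\cE \mapsto \cE * \Wh$. It is continuous and $\cQ$-linear, and commutes with extension of coefficients.
\end{definition}

Let $\Sph$ be the bounded constructible $G[[t]]$-equivariant derived category of $\Gr$, acting on $\cA$ at $x$. Over $\bQ$, derived Satake \cite{BF, AG} identifies it with coherent complexes on $(1 \times_{\check{G}} 1)/\check{G}$. The \emph{tempered} subcategory of $\cA_\bQ$ is generated under colimits by the images of those kernels that correspond to perfect complexes.

\begin{theorem}[\cite{GLC}]\label{CharZero}
Over $\bQ$, the functor $\bL$ restricts to an equivalence $\cA_\bQ^c \simeq \Coh_{\Nilp}(\Loc_\bQ)$, and the unit $\cO \rightarrow \bL(\Wh)$ is an isomorphism. The tempered subcategory is generated by the objects $V * \Wh$.
\end{theorem}

These are the full and the tempered Betti statements. Part I of \cite{GLC} shows that they are equivalent to the de Rham statement, which Part V proves. They are formulated there over an algebraically closed field, and descend to $\bQ$.

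\section{Finiteness of compact objects}
Here we show that one compact object generates $\cA$ under Hecke functors. Then we prove that compact objects are generically $S$-constructible, and bound their Hecke translates from below.

\subsection{Instability}
Let $\alpha_i$ and $\check{\alpha}_i$ be the simple roots and coroots of $G$, and $P_i$ the maximal parabolics. Choose positive multiples $\omega_i$ of the fundamental coweights lying in the coroot lattice. Choose positive multiples $\varpi_i$ of the fundamental weights lying in the root lattice, such that $d \coloneqq \varpi_i(\check{\rho})$ is independent of $i$. Let $M_i$ be the irreducible representation of $G$ with highest weight $\varpi_i$.

Let $\nu = \nu(E)$ be the Harder--Narasimhan coweight of a bundle $E$, projected to the span of the coroots. The slopes of an associated vector bundle for the adjoint group are the values of its weights at $\nu$. So the largest slope of $M_{i, E}$ is $\varpi_i(\nu)$. If $\alpha_i(\nu) > 0$, then the canonical $P_i$-reduction gives a line subbundle of $M_{i,E}$ of that degree, and \beq \label{Gap} \text{every other line subbundle has degree at most } \varpi_i(\nu) - \alpha_i(\nu).\eeq

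Define the \emph{height} $h \coloneqq \max_i \varpi_i(\nu)$, or $h \coloneqq 0$ if $G$ is a torus. The locus $h \leq r$ is open, and quasi-compact in each component. Writing $\nu = (h/d)\check{\rho} - \sum m_j \check{\alpha}_j$, with $0 \leq m_j \leq h - \varpi_j(\nu)$, shows that \beq \label{Steep} \alpha_i(\nu) \geq h/d - 2(h - \varpi_i(\nu)).\eeq

\begin{proposition}\label{Generator}
There is an object $P_0 \in \cA^c$ such that the objects $V * P_0$ generate $\cA$.
\end{proposition}
\begin{proof}
Choose finitely many components of $\Bun_G$ that represent all of them up to central modification. Let $P_0$ be a sum of objects $P_E$, one for each stratum in these components that meets the bounded locus where all $\alpha_i(\nu) \leq \alpha_i(\omega_i)$.

Suppose that the right orthogonal of the $V * P_0$ is nonzero. It is stable under Hecke functors. Choose an object $\cF$ in it and a bundle $E$ with $\cF_E \neq 0$, such that $\sum_j \varpi_j(\nu(E))$ is minimal. Set $\nu \coloneqq \nu(E)$. Then $\alpha_i(\nu) > \alpha_i(\omega_i)$ for some $i$. Modifying the canonical $P_i$-reduction by $-\omega_i$ at $x$ gives a bundle $E'$ with $\nu(E') = \nu - \omega_i$.

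Consider the Schubert variety of modifications of $E'$ whose open orbit contains $E$. Each of its points $E''$ satisfies $M_{j, E''} \subset M_{j, E'}(\varpi_j(\omega_i) x)$, so $\varpi_j(\nu(E'')) \leq \varpi_j(\nu)$ for all $j$. By minimality, $\cF_{E''} \neq 0$ forces $\nu(E'') = \nu$. Then \eqref{Gap} shows that $M_{i, E''}$ contains $L(\varpi_i(\omega_i)x)$, where $L \subset M_{i, E'}$ is the canonical line.

This last condition defines a projective variety, stable under a maximal torus of $P_i$. It has only one fixed point, because $\omega_i$ is central in the Levi. So it is the single point $E$. For suitable $V$, the stalk $(V * \cF)_{E'}$ is therefore a shift of $\cF_E$. This contradicts minimality.
\end{proof}

\subsection{Constructibility over the excursion algebra}
Stalks of compact objects usually have infinite rank. The following is the correct finiteness statement.

\begin{proposition}\label{Finite}
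Generically $P_0$ is $S$-constructible, and $P_0 \in \langle u_! \cG \rangle$ for a bounded complex $\cG$ on a variety $u: Y \rightarrow \Bun_G$. Hence every compact object of $\cA$ is $S$-constructible and concentrated on a quasi-compact open substack.
\end{proposition}
\begin{proof}
Let $U$ be the locus $h \leq r$ in finitely many components, chosen large. By Lemma \ref{Extend}, extension by zero from $U$ is left adjoint to restriction on nilpotent sheaves. So $P_0$ is concentrated on $U$.

Adding level structure, write $U = Y/H$ with $Y$ a smooth variety and $H$ a connected algebraic group. Call a sheaf $\cG$ on $Y$ nilpotent if its singular support lies in the pullback of $\Nilp$. Its pullback under the action map is then a local system on $H$ with values in sheaves on $Y$. Since $H$ has the homotopy type of a finite complex, \beq \label{Bar} u^! u_! \cG \in \langle \cG \rangle.\eeq So on nilpotent sheaves, $u_!$ preserves nilpotence and $S$-constructibility. It preserves compactness because $u^!$ is continuous.

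By Lemma \ref{Rational}, $u^! P_{0, \bQ}$ is $S_\bQ$-constructible. Fix a finite semialgebraic decomposition of $Y$ into open simplices, refining the stratification. Sheaves constructible for it are representations of a finite poset, and nilpotence is the vanishing of finitely many microstalks. So generically $u^! P_{0, \bQ}$ comes from an $S$-constructible nilpotent sheaf $\cG$. A representation of a finite poset with perfect values is compact. Therefore $u_! \cG$ is $S$-constructible and compact in the category $\cA \otimes S$ of nilpotent sheaves of $S$-modules.

The $S$-linear structure on $\cA$ gives a functor that preserves compactness, \[m: \cA \otimes S \rightarrow \cA, \qquad \cF \mapsto \cF \otimes_{S \otimes S} S.\] Here $m(\cF)$ is the finite Koszul complex that identifies the two actions of $S$ on $\cF$. So $m(u_! \cG)$ is compact and $S$-constructible, and lies in $\langle u_! \cG \rangle$.

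Work over $\bQ$ and regard $P_0$ as an object of $\cA \otimes S$. The bar resolution for $u$ and \eqref{Bar} show that it is generated under colimits by shifts of $u_! \cG$. Also $P_0$ is a retract of $m(P_0) \simeq P_0 \otimes_S (S \otimes_{S \otimes S} S)$. By compactness $P_0 \in \langle m(u_! \cG) \rangle$ over $\bQ$, and hence generically. The last sentence of the proposition follows from Proposition \ref{Generator}.
\end{proof}

We used two lemmas. The first is a version with arbitrary coefficients of Theorem 14.1.5 of \cite{AGKRRV}, and we adapt its proof.

\begin{lemma}\label{Extend}
For $r$ large and any coefficient ring, extension by zero from the locus $h \leq r$ preserves nilpotent singular support.
\end{lemma}
\begin{proof}
Exhaust $\Bun_G$ by raising the bounds on the $\varpi_i(\nu)$ one at a time, keeping them within a fixed distance of each other. By \eqref{Steep}, each step adds a closed substack $Z$ on which some $\varpi_i(\nu)$ is constant and $\alpha_i(\nu) > 2g$. It suffices to treat one step.

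Write $\frl \oplus \frn$ for the Lie algebra of $P_i$. By Sections 9--11 of \cite{DG15}, reductions to the opposite parabolic give smooth charts $D \times \bC^a$ covering a neighborhood of $Z$. Here $D$ is a chart for Levi bundles, and the preimage of $Z$ is $D \times 0$. The map to $\Bun_G$ is invariant under a linear $\bC^\times$-action on $\bC^a$ with positive weights.

Let $\cN$ be the pullback of $\Nilp$. A Higgs field at a point of $D \times 0$ takes values in $\frl \oplus \frn$, and is nilpotent exactly when its $\frl$-component is. Its $\frn$-component is the conormal direction. So whether a covector $(z, 0; \eta, \xi)$ lies in $\cN$ does not depend on $\xi$.

Let $\cF$ be the pullback to $D \times (\bC^a - 0)$ of a nilpotent sheaf, and $\cF_1$ its restriction to $D \times S^{2a - 1}$. The extension by zero of $\cF$ is the pushforward of $\cF_1 \boxtimes \bZ_{(0, \infty)}$ along the proper map \[D \times S^{2a - 1} \times \bR \rightarrow D \times \bC^a, \qquad (z, v, t) \mapsto (z, t \cdot v).\] Suppose that $(z, 0; \eta, \xi)$ is in its singular support. By Proposition 5.4.4 of \cite{KS}, some $(z, v; \eta, 0)$ is in the singular support of $\cF_1$. Then $(z, t \cdot v; \eta, 0) \in \cN$ for all $t > 0$. Since $\cN$ is closed, it contains $(z, 0; \eta, 0)$, and hence $(z, 0; \eta, \xi)$.
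\end{proof}

\begin{lemma}\label{Rational}
If $P, P' \in \cA_\bQ^c$ then $\Hom(P, P')$ is perfect over $S_\bQ$.
\end{lemma}
\begin{proof}
By \cite{AG}, the Ext groups on $\Loc^\square$ between $\bL P$ and $\bL P'$ form a finitely generated graded module over $A_0 \otimes \Sym \check{\frg}$. It is supported on pairs $(\sigma, \xi)$ with $\xi$ nilpotent and fixed by $\sigma$. The Jacobson--Morozov cocharacter contracts $\xi$ to zero, while $\sigma$ has a limit. So invariant functions of positive degree in $\xi$ vanish on the support. Therefore the invariants of this module are finitely generated over $A_0^{\check{G}}$. Now apply Theorem \ref{CharZero}.
\end{proof}

\subsection{A uniform estimate}
The cohomological amplitude of a Hecke functor grows with $V$. On compact objects, Artin vanishing gives a lower bound that does not.

\begin{proposition}\label{Artin}
For $P, P' \in \cA^c$, the complexes $\Hom(V * P, P')$ are bounded below uniformly in $V$.
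\end{proposition}
\begin{proof}
By adjunction and Propositions \ref{Generator} and \ref{Finite}, it suffices to bound the stalks $(V * u_! \cG)_E$. Base change writes such a stalk as $\Gamma_c(Y, \cG \otimes \cT)$, where \[\cT_y \simeq (a_{y!} \cS_V)_E.\] Here $a_y$ is the map to $\Bun_G$ from the support of $\cS_V$, given by modifying the bundle $u(y)$. It is affine, because its fibers classify isomorphisms over $X - x$ with bounded poles at $x$.

For each residue field $k$ of $\bZ'$, Artin vanishing places $a_{y!} \cS_V \otimes k$ in nonnegative perverse degrees. So the stalks of $\cT$ have Tor amplitude at least $-\dim \Bun_G$. This proves the proposition, since $\cG$ is bounded and $\Gamma_c$ is left exact.
\end{proof}

\section{Convexity}
Here we prove that a sheaf which has been pushed far into the unstable locus by costandard convolution stays there. The proof works for any coefficients and does not use singular support.

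\subsection{Iwahori level structure}
Let $t$ be a coordinate at $x$. Let $I \subset G[[t]]$ be the Iwahori subgroup, $I^+$ its prounipotent radical, and $T$ the maximal torus. Let $\cY$ be the stack of bundles with $I^+$-level structure at $x$. We represent its points by a bundle on $X - x$ with a trivialization $\tau$ on the punctured disc, up to the left action of $I^+$. The height $h$ pulls back to $\cY$.

The universal monodromic affine Hecke category $\cH$ consists of sheaves on $I^+ \backslash G((t))/I^+$ that are locally constant along $T$-orbits \cite{DT2}. It acts on \emph{monodromic} sheaves on $\cY$, meaning those locally constant along $T$-orbits. Its costandard objects $\nabla_w$ multiply when lengths add. For a simple reflection $s$, the rank one calculation of \cite{Tay} gives \beq \label{Inverse} \nabla_s * \Delta_s \simeq \Delta_s * \nabla_s \simeq \Delta_1.\eeq

Let $W^{\aff}$ be the affine Weyl group, acting on the real span of the coroots with closed fundamental alcove $\fra$. Say that $w$ \emph{precedes} $w'$ if some line segment from the interior of $\fra$ to the interior of $w'^{-1} \fra$ meets the interior of $w^{-1} \fra$. Let $c$ bound the absolute values on $\fra$ of all weights of all $M_i$.

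\begin{theorem}\label{Convex}
There is a constant $r_0$ with the following property. Let $r \geq r_0$, let $\cF$ be a monodromic sheaf concentrated on $h \leq r$, and let $w$ precede $w'$. If $\nabla_w * \cF$ vanishes on $h \leq r + 2c$, then $\nabla_{w'} * \cF$ vanishes on $h \leq r$.
\end{theorem}

\subsection{Parabolic degrees}
For a vector $v = \sum v_\chi \in M_i((t))$ decomposed by weight, and a point $\theta$ of the apartment, set $\val_\theta(v) \coloneqq \min_\chi (\val(v_\chi) + \chi(\theta))$. This is invariant under the parahoric subgroup of $\theta$.

A \emph{reduction} at $y \in \cY$ means a reduction of the generic fiber to some $P_i$. Represent it by a rational section $v$ of $M_{i, E}$ spanning the corresponding line. For $\theta \in \fra$ define \[\beta_v(y, \theta) \coloneqq \val_\theta(\tau v) + \sum_{z \neq x} \val_z(v) \qquad \text{and} \qquad H(y, \theta) \coloneqq \max(0, \max_v \beta_v(y, \theta)).\] By the Iwasawa decomposition, the $I$-orbit of $\tau v$ contains an extremal weight vector. So $\beta_v(y, -)$ is affine on $\fra$, and $H(y, -)$ is convex and piecewise affine. Moreover $\beta_v(y, 0)$ is the degree of the line subbundle spanned by $v$. By \eqref{Steep} we get $H(y, 0) = h(y)$, and therefore \beq \label{Close} |H(y, \theta) - h(y)| \leq c.\eeq

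Let $s \in W^{\aff}$ be a simple reflection. Let $\alpha$ be the linear part of its affine root, $U_s \subset I$ its root subgroup, and $I_s = I \sqcup I \dot{s} U_s$ its parahoric. The \emph{$s$-line} through $y$ is the map $I^+ \backslash I_s \rightarrow \cY$ given by acting on $\tau$. All its points have the same reductions. If $\theta$ lies on the wall of $s$, then $\beta_v(-, \theta)$ and $H(-, \theta)$ are constant on the line.

Fix a reduction $v$. Choose the base point $\tau$ of the line so that $\tau v$ is a weight vector, of weight $\chi$ with $\chi(\check{\alpha}) \geq 0$. Then $U_s$ fixes $\tau v$. So there is an affine function $\beta$ with linear part $\chi$ such that \beq \label{TwoCells} \beta_v = \beta \text{ on the closed cell } I\tau, \qquad \beta_v = \beta \circ s \text{ on the open cell } I \dot{s} U_s \tau.\eeq

\begin{lemma}\label{Constant}
There is a constant $r_0$ with the following property. Suppose that $\theta \in \fra$ lies on the wall of $s$, that $\beta_v(y, \theta) = H(y, \theta) > r_0$, and that $\chi(\check{\alpha}) > 0$. Then every monodromic sheaf on $\cY$ is locally constant on the open cell.
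\end{lemma}
\begin{proof}
Let $E$ be the bundle at the base point, and suppose that $v$ is a reduction to $P_i$. By \eqref{Close}, the line spanned by $v$ has degree at least $h - 2c$, and $h > r_0 - c$. So $h - \varpi_i(\nu) \leq 2c$. For $r_0$ large, \eqref{Steep} gives $\alpha_i(\nu) > \max(2c, 2g)$. Then $v$ is the canonical reduction by \eqref{Gap}.

Let $N_E$ be the unipotent radical of this reduction, a group scheme over $X$. It is filtered by vector bundles with slopes greater than $2g$, whose twists by $-2x$ have no $H^1$. So every section of $N_E$ on the punctured disc is the product of a section on the disc that is trivial modulo $t^2$ and a section on $X - x$.

Since $\chi(\check{\alpha}) > 0$, this applies to $\tau^{-1} u \tau$ for $u \in U_s$. The second congruence subgroup lies in $I^+ \cap \dot{s}^{-1} I^+ \dot{s}$. Therefore the points $\dot{s} u \tau$ of $\cY$ are all isomorphic. So $\dot{s} U_s \tau$ maps to a single residual gerbe, and every sheaf is locally constant along it. The open cell is the product of $\dot{s} U_s \tau$ with $T$.
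\end{proof}

\subsection{Proof of Theorem \ref{Convex}}
Perturb the segment so that it crosses one wall at a time. It gives a reduced expression $w' = s_m \dots s_1$, with $w = s_l \dots s_1$ for some $l$. Set \[\cF_j \coloneqq \nabla_{s_j} * \dots * \nabla_{s_1} * \cF.\] Fold the segment into a billiard path in $\fra$, with legs numbered $0, \dots, m$. Between legs $j$ and $j + 1$ it reflects in the wall of $s_{j + 1}$. We prove the following by induction on $j$.
\begin{enumerate}
\item[$(*)$] If $\cF_j$ has a nonzero stalk at $y$, then either $H(y, -) \leq r + c$ at the start of leg $j$, or $H(y, -)$ is nondecreasing along leg $j$.
\end{enumerate}
For $j = 0$ this follows from \eqref{Close}. Assume it for $j$ and write $s \coloneqq s_{j + 1}$. The path reaches the wall at a point $\theta$, with a velocity $e$ satisfying $\alpha(e) < 0$, and leaves with velocity $se$.

Consider an $s$-line on which $\cF_{j + 1}$ is nonzero and $H(-, \theta) > r + c$. By base change, $\cF_{j + 1}$ on this line is calculated from $\cF_j$ on the same line, which must also be nonzero. Fix a reduction $v$ attaining the maximum $H(-, \theta)$, and use the notation of \eqref{TwoCells}. The slopes of $\beta_v$ along the path are as follows, where $\chi(e) \leq \chi(se)$.
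\[\begin{array}{c|cc} & \text{closed cell} & \text{open cell} \\ \hline \text{leg } j & \chi(e) & \chi(se) \\ \text{leg } j + 1 & \chi(se) & \chi(e) \end{array}\]

Let $y$ be a point of the line at which $\cF_j$ is nonzero. By $(*)$ and convexity, the left derivative of $H(y, -)$ at the end of leg $j$ is nonnegative. The left derivative of a maximum of affine functions is the least slope among those attaining it. So $\beta_v(y, -)$ has nonnegative slope along leg $j$. In particular $\chi(se) \geq 0$.

\begin{enumerate}
\item[-] If $\chi(e) \geq 0$, then $\beta_v$ has nonnegative slope along leg $j + 1$ on both cells.

\item[-] If $\chi(e) < 0$, then $\cF_j$ vanishes on the closed cell and $\chi(\check{\alpha}) > 0$. By Lemma \ref{Constant}, the restriction of $\cF_j$ to the line is the extension by zero of a local system on the open cell. So it is generated under colimits by shifts of $\Delta_s$. By \eqref{Inverse}, $\cF_{j + 1}$ vanishes on the open cell. On the closed cell the slope along leg $j + 1$ is $\chi(se) \geq 0$.
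\end{enumerate}

\noindent In both cases, wherever $\cF_{j + 1}$ is nonzero on the line, $H$ has nonnegative right derivative at the start of leg $j + 1$. By convexity this proves $(*)$ for $j + 1$.

By hypothesis and \eqref{Close}, $H > r + c$ throughout leg $l$ wherever $\cF_l$ is nonzero. This property passes from leg $j$ to the start of leg $j + 1$ because $H(-, \theta)$ is constant on $s$-lines, and then to all of leg $j + 1$ by $(*)$. For $j = m$ it implies, by \eqref{Close}, that $\cF_m$ vanishes on $h \leq r$. \qed

\subsection{Spreading out infinitely many vanishing statements}
For a set $J$ of simple roots, let $\Sigma_J \coloneqq \sum_{j \in J} \bN \omega_j$. We write $\nabla_\lambda$ for the costandard object of the translation by $\lambda$. Below, `almost all' means all but finitely many.

\begin{corollary}\label{Escape}
Let $\cF$ be a monodromic sheaf of $S$-modules concentrated on a quasi-compact open substack of $\cY$, such that $\nabla_\lambda * \cF$ is $S$-constructible for all $\lambda \in \Sigma_J$. Suppose that for every $r$, the sheaf $\nabla_\lambda * \cF_\bQ$ vanishes on $h \leq r$ for almost all $\lambda \in \Sigma_J$.

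Fix $r$. Then generically $\nabla_\lambda * \cF$ vanishes on $h \leq r$ for almost all $\lambda \in \Sigma_J$.
\end{corollary}
\begin{proof}
Increase $r$ so that $r \geq r_0$ and $\cF$ is concentrated on $h \leq r$. Every point of the real cone on $\Sigma_J$ is within a bounded distance of $\Sigma_J$. So there is a constant $b$ with the following property. For every radius $R$ and every $\lambda \in \Sigma_J$ with $|\lambda| \geq R$, some element of the form $v \lambda'$ precedes $\lambda$, where \[v \in W^{\aff}, \quad \ell(v) \leq b, \qquad \lambda' \in \Sigma_J, \quad R - b \leq |\lambda'| \leq R + b.\] Choose $R$ so that, for these finitely many $\lambda'$, the sheaves $\nabla_{\lambda'} * \cF_\bQ$ vanish on $h \leq r + 2c(b + 1)$. By $S$-constructibility the same holds generically.

The object $\nabla_{v \lambda'}$ is obtained from $\nabla_{\lambda'}$ by at most $b$ convolutions with $\nabla_s$ or $\Delta_s$. By \eqref{Close}, $h$ varies by at most $2c$ along an $s$-line. So $\nabla_{v \lambda'} * \cF$ vanishes on $h \leq r + 2c$, and Theorem \ref{Convex} applies.
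\end{proof}

\section{The big tilting kernel}
Here we use $\Xi$ to express spherical Hecke functors in terms of costandard convolution.

\subsection{The Arkhipov--Bezrukavnikov functor}
Let $\check{B} \subset \check{G}$ be the Borel for which the line bundles $\cO(\lambda)$ with $\lambda$ strictly dominant are ample. Let $p: B\check{B} \rightarrow B\check{G}$ be the projection, so that $p_* \cO(\lambda) \simeq V_\lambda$ for dominant $\lambda$.

Extending \cite{AB}, Dhillon and Taylor \cite{DT1, DT2} construct a monoidal functor from $\Perf(\check{B}/\check{B})$ to $\cH$ over $\bZ$. We restrict it to $\Perf(B\check{B})$. It sends $\cO(\lambda)$ to $\nabla_\lambda$ for dominant $\lambda$, and $p^*V$ to the central sheaf of $V$. The pushforward of that central sheaf to $\Gr$ is $\cS_V$, compatibly with tensor products \cite{Gai01, AR}.

Pushing forward to $\Gr$ therefore gives a functor $\bJ$ from $\Perf(B\check{B})$ to $I^+$-equivariant constructible complexes on $\Gr$. It is linear for $\Perf(B\check{B})$ acting on the left through $\cH$, and for $\Perf(B\check{G})$ acting on the right through Satake.

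Convolving such a kernel with a sheaf on $\Bun_G$ gives a monodromic sheaf on $\cY$. Let $\cR_{\check{B}}$ be the ind-completion of $\Perf(B\check{B})$, and set \[\widetilde{\cQ} \coloneqq \cR_{\check{B}} \otimes_{\cR} \cQ \simeq \Mod_A(\cR_{\check{B}}).\] The formula $\cE' \boxtimes \cE'' \mapsto \bJ(\cE') * (\cE'' * \Wh)$ defines a functor $\cE \mapsto \cE \star \Wh$ from $\widetilde{\cQ}$ to monodromic sheaves of $S$-modules on $\cY$. It satisfies \beq \label{Twist} \cE(\lambda) \star \Wh \simeq \nabla_\lambda * (\cE \star \Wh) \quad \text{for dominant } \lambda.\eeq If $\cE$ is compact then, by Proposition \ref{Finite}, $\cE \star \Wh$ is $S$-constructible and concentrated on a quasi-compact open substack. We also write $p_*: \widetilde{\cQ} \rightarrow \cQ$ for the induced pushforward.

\subsection{The Casselman--Shalika formula}
We need two properties of the big tilting sheaf $\Xi \in \cH$, for which see \cite{Tay, DT2}. It has standard and costandard filtrations indexed by the finite Weyl group. It also corepresents vanishing cycles for a generic character. Sheaves pulled back from a partial flag variety have no such vanishing cycles, so $\Xi$ pushes forward to zero there. Hence $\Xi * -$ kills every sheaf that is equivariant for a minimal parabolic of $G$.

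Since the center of $G$ is connected, there is a coweight $\varsigma$ with $\alpha_i(\varsigma) = 1$ for all $i$.

\begin{definition}
Define the big tilting kernel $\Theta \coloneqq \Xi * \bJ(\cO(\varsigma))$, a constructible complex on $\Gr$.
\end{definition}

The following is a form of the Iwahori--Whittaker model of the Satake category \cite{ABBGM, BGMRR}.

\begin{proposition}\label{CS}
Generically, for all $\cE \in \Perf(B\check{B})$, the counit $p^* p_* \cE \rightarrow \cE$ induces an isomorphism $\Theta * p_* \cE \simeq \Xi * \bJ(\cE(\varsigma))$. Consequently \beq \label{CSGlobal} \Theta * (p_* \cE * \Wh) \simeq \Xi * (\cE(\varsigma) \star \Wh) \quad \text{for all } \cE \in \widetilde{\cQ}.\eeq
\end{proposition}
\begin{proof}
The Koszul complexes of the surjections $V_{\omega_i} \otimes \cO \rightarrow \cO(\omega_i)$ show that finitely many line bundles generate $\Perf(B\check{B})$ over $\Perf(B\check{G})$. So it suffices to work over $\bQ$.

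Let $s$ be a finite simple reflection. If $\mu$ is dominant and fixed by $s$, then $\bJ(\cO(\mu))$ is a shift of the $*$-extension of the constant sheaf from an $I_s$-stable orbit. So it is killed by $\Xi$. Let $\check{P}_s \supset \check{B}$ be the minimal parabolic and $p_s: B\check{B} \rightarrow B\check{P}_s$ the projection. These $\cO(\mu)$ include all powers of an ample line bundle on $\check{G}/\check{P}_s$, so they generate $\Perf(B\check{P}_s)$ over $\Perf(B\check{G})$. Therefore $\Xi * \bJ(p_s^* \cE') \simeq 0$ for every $\cE'$.

The fiber of $p_s^* p_{s*} \cE \rightarrow \cE$ has the form $(p_s^* \cE')(-\varsigma)$. So this map becomes an isomorphism after twisting by $\varsigma$ and applying $\Xi * \bJ$. Composing these maps along a reduced expression of the longest element gives $p^* p_* \cE \rightarrow \cE$, by the Bott--Samelson resolution of $\check{G}/\check{B}$. Tensoring with $\cQ$ over $\cR$ gives \eqref{CSGlobal}.
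\end{proof}

\subsection{Tempered objects}
Convolution by $\Theta$ has a left adjoint, given by the inverted Verdier dual kernel $\Theta^\vee$, suitably shifted. Set \[\Omega \coloneqq \Theta^\vee * \Theta \quad \text{and} \quad C \coloneqq \cone(\Omega \rightarrow \delta),\] where $\delta$ is the unit of $\Sph$ and the map is the counit. The use of Whittaker averaging to describe tempered objects follows \cite{Ber}.

\begin{proposition}\label{Tempered}
Generically the following hold.
\begin{enumerate}
\item \label{T1} $C$ is a finite iterated extension of objects $\cS_V[i]$ with $i \geq 1$.
\item \label{T2} $\Omega * \cA^c \subset \langle V * \Wh \rangle$, and $\Wh \in \langle \Omega * P_1 \rangle$ for some $P_1 \in \cA^c$.
\item \label{T3} There is an $r$ such that $\Hom(\Wh, \cF) \simeq 0$ whenever $\cF \in \cA$ and $\Theta * \cF$ vanishes on $h \leq r$.
\end{enumerate}
\end{proposition}
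\begin{proof}
First work over $\bQ$. Convolution by $\Xi$ is exact, because $\Xi$ has standard and costandard filtrations. So $\Theta$ is perverse. It is nonzero, since on the $G[[t]]$-orbit of $\varsigma$ it is pulled back from the big tilting sheaf on the flag variety. Convolution by Satake sheaves is exact. Therefore \[\Hom(\Omega, \cS_V) \simeq \Hom(\Theta, \Theta * \cS_V)\] lies in nonnegative degrees, so $\Omega$ lies in nonpositive perverse degrees. The counit is nonzero, hence surjective on perverse $H^0$. This gives \eqref{T1} over $\bQ$, and hence generically.

By Proposition \ref{CS}, $\Theta * \cS_{V_\lambda}$ is $*$-extended from the $G[[t]]$-orbit of $\varsigma + \lambda$. So $\Hom(\Omega, \cS_{V_\lambda})$ vanishes for almost all $\lambda$. It is always bounded, because $I^+$ is prounipotent. Thus $\Omega$ corresponds under derived Satake to a nonzero perfect complex. Since $1 \times_{\check{G}} 1$ has one point, its twists by representations generate all perfect complexes. So $\Omega * \cA_\bQ$ generates the tempered subcategory.

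By Theorem \ref{CharZero} we have $\Omega * P_0 \in \langle V * \Wh \rangle$ and $\Wh \in \langle \Omega * P_1 \rangle$ for some $P_1 \in \cA^c$, first over $\bQ$ and then generically. Moving a Hecke functor to a point other than $x$ shows that \beq \label{Commute} \Omega * (V * \cF) \simeq V * (\Omega * \cF) \quad \text{for } \cF \in \cA.\eeq So Proposition \ref{Generator} gives \eqref{T2}.

Finally $\Hom(\Omega * P_1, \cF) \simeq \Hom(\Theta * P_1, \Theta * \cF)$, and $\Theta * P_1$ is concentrated on a quasi-compact open substack. This gives \eqref{T3}.
\end{proof}

\section{Globalizing Soergel's Endomorphismensatz}
Here we prove that $\cO \rightarrow \bL(\Wh)$ is generically an isomorphism. For compact $\cE \in \cQ$, set \[D(\cE) \coloneqq \cone\big(\Hom(\cO, \cE) \rightarrow \Hom(\Wh, \cE * \Wh)\big) \quad \text{and} \quad D_\lambda \coloneqq D(V_\lambda \otimes \cO).\] We must show that generically all $D_\lambda$ vanish at once.

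\subsection{The Koszul complex}
Fix a set $J$ of simple roots. The ring of covariants \[B_J \coloneqq \bigoplus_{\lambda \in \Sigma_J} (A_0 \otimes V_\lambda)^{\check{G}}\] is generated over its degree zero part by finitely many elements $f_1, \dots, f_q$, of nonzero degrees $\lambda_1, \dots, \lambda_q$. Define \[\cK \coloneqq \bigotimes_a \fib(f_a: \cO \rightarrow \cO(\lambda_a)) \; \in \; \widetilde{\cQ}.\]

\begin{proposition}\label{Koszul}
Fix a dominant coweight $\mu$. Generically $D(p_* \cK(\mu + \lambda)) \simeq 0$ for almost all $\lambda \in \Sigma_J$.
\end{proposition}
\begin{proof}
Lemma \ref{Covariants}\eqref{C1} takes care of the first term in the cone. For the second term, let $\cF \coloneqq \cK(\mu + \varsigma) \star \Wh$. Equations \eqref{Twist} and \eqref{CSGlobal} give \[\Theta * (p_* \cK(\mu + \lambda) * \Wh) \simeq \Xi * \nabla_\lambda * \cF.\] Convolution by $\Xi$ acts along the fibers of $\cY \rightarrow \Bun_G$. By Proposition \ref{Tempered}\eqref{T3}, it therefore suffices that $\nabla_\lambda * \cF$ vanish on $h \leq r$ for almost all $\lambda$, for one fixed $r$. By Corollary \ref{Escape}, it suffices to prove this over $\bQ$ for every $r$.

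So work over $\bQ$. The structure sheaf of the diagonal of $\check{G}/\check{B}$ lies in the equivariant thick subcategory generated by finitely many external products $\cE_b \boxtimes \cE'_b$. Hence every $\cE \in \widetilde{\cQ}$ lies in $\langle \cE_b \otimes p^* p_*(\cE'_b \otimes \cE) \rangle$. It follows that \[\nabla_\lambda * \cF \in \langle \bJ(\cE_b) * \cF_{b, \lambda} \rangle, \qquad \cF_{b, \lambda} \coloneqq p_*(\cE'_b \otimes \cK(\mu + \varsigma + \lambda)) * \Wh \; \in \; \cA.\] The kernels $\bJ(\cE_b)$ have bounded support, and the $\cF_{b, \lambda}$ live on a fixed finite set of components. So it suffices to show that $\cF_{b, \lambda}$ vanishes on any given stratum for almost all $\lambda$.

By Theorem \ref{CharZero}, its stalk at $E$ is \[\Gamma\big(\Loc^\square/\check{B}, \; p^*(\bL P_E)^\vee \otimes \cE'_b \otimes \cK(\mu + \varsigma + \lambda)\big).\] The dual $(\bL P_E)^\vee$ is a bounded coherent complex, because $\Loc$ is quasi-smooth and hence Gorenstein. Now apply Lemma \ref{Covariants}\eqref{C2}.
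\end{proof}

We used the following consequence of invariant theory.

\begin{lemma}\label{Covariants}
Each of the following complexes vanishes for almost all $\lambda \in \Sigma_J$:
\begin{enumerate}
\item \label{C1} $\Hom(\cO, p_* \cK(\mu + \lambda))$ over $\bZ'$, for fixed dominant $\mu$,
\item \label{C2} $\Gamma(\Loc^\square/\check{B}, \cG \otimes \cK(\lambda))$ over $\bQ$, for fixed bounded coherent $\cG$.
\end{enumerate}
\end{lemma}
\begin{proof}
In case \eqref{C1} take $\cG \coloneqq \cO(\mu)$. Both complexes are the degree $\lambda + \sum \lambda_a$ part of the Koszul complex of the $f_a$ acting on \[M \coloneqq \bigoplus_{\lambda \in \Sigma_J} \Gamma(\Loc^\square/\check{B}, \cG(\lambda)).\] The Koszul homology of a finitely generated graded $B_J$-module is finitely generated and killed by the $f_a$, so it occupies finitely many degrees. It therefore suffices that the total cohomology of $M$ be finitely generated.

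The total space of $\bigoplus_{j \in J} \cO(-\omega_j)$ over $\check{G}/\check{B}$ is proper over $\Spec \bigoplus_{\Sigma_J} V_\lambda$. So before taking $\check{G}$-cohomology we have a bounded complex with finitely generated cohomology over $A_0 \otimes \bigoplus V_\lambda$. Over $\bQ$, taking invariants finishes the proof. In case \eqref{C1}, use \eqref{Afinite} to replace $A$ by some $V_{\mu'} \otimes A_0$. There is then no higher cohomology, as in Lemma \ref{Good}, and the invariants are finitely generated by \cite{Ses}.
\end{proof}

\subsection{Proof of Theorem \ref{End}}
If $\lambda$ is not in the coroot lattice, then both terms defining $D_\lambda$ vanish. Indeed the center of $\check{G}$ acts trivially on $A$, and $V_\lambda * \Wh$ lives on a different component from $\Wh$. The remaining dominant coweights form a finite union of \emph{sectors} $\mu + \Sigma_J$, with $\mu$ dominant. We show by induction on $|J|$ that generically $D_\lambda$ vanishes on any given sector.

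If $J$ is empty, then the sector is the single coweight $\mu$. By Lemma \ref{Good} and Proposition \ref{Finite}, $D_\mu$ is perfect over $S$. It vanishes over $\bQ$ by Theorem \ref{CharZero}, and hence generically.

Now let $J$ be nonempty, and set $\lambda_0 \coloneqq \sum \lambda_a$. The complex $p_* \cK(\mu + \lambda)$ is built from the $V_{\mu + \lambda + \lambda'} \otimes \cO$, with one term for each subsum $\lambda'$ of the $\lambda_a$. So by Proposition \ref{Koszul}, generically and for almost all $\lambda \in \Sigma_J$, \beq \label{Recursion} D_{\mu + \lambda + \lambda_0} \in \langle D_{\mu + \lambda + \lambda'} : \lambda' \text{ a proper subsum} \rangle.\eeq The coweights of the sector that do not occur on the left side of \eqref{Recursion} form a finite union of sectors with smaller $J$. By induction $D$ generically vanishes on them. Then \eqref{Recursion} shows that it vanishes on the whole sector, with no further change of $n$.

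The $V_\lambda$ generate $\cR$, so $\cO \simeq \bL(\Wh)$. Since $\bL$ is $\cQ$-linear, the functor $\cE \mapsto \cE * \Wh$ is fully faithful. \qed

\section{Globalizing Soergel's Struktursatz}
Here we prove that $\bL$ is fully faithful on all compact objects, and identify its image.

\subsection{Full faithfulness}
Compact objects need not be tempered, but the kernel $C$ approximates them by tempered ones.

\begin{theorem}\label{Struktursatz}
Generically $\bL$ restricts to a fully faithful functor $\cA^c \rightarrow \Coh(\Loc)$. The same then holds over every field $k$ in which $n$ is invertible.
\end{theorem}
\begin{proof}
Let $P \in \cA^c$. We first show that $\bL P$ is bounded. The highest weight structure gives every $M \in \cR$ an exhaustive filtration whose graded pieces are dual Weyl modules tensored with the complexes $\Hom(V_\lambda^*, M)$. So we must bound $\Hom(\Wh, V_\lambda * P)$ uniformly in $\lambda$.

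By Proposition \ref{Tempered}\eqref{T2}, we may replace $\Wh$ by $\Omega * P_1$. The triangle identity splits $\Theta * \Omega \rightarrow \Theta$. By adjunction and \eqref{Commute}, \[\Hom(\Omega * P_1, V_\lambda * P) \quad \text{is a retract of} \quad \Hom(\Omega * P_1, V_\lambda * \Omega * P).\] By Proposition \ref{Tempered}\eqref{T2} and Theorem \ref{End}, the latter is $\Hom(\cO, V_\lambda \otimes \cE)$ for a fixed compact $\cE$. So Lemma \ref{Good} gives the bound.

Now consider the triangle \[P^{(m)} \rightarrow P \rightarrow C^{*m} * P.\] The first term is an iterated extension of the $\Omega * C^{*j} * P$ for $j < m$, so it lies in $\langle V * \Wh \rangle$. By Proposition \ref{Tempered}\eqref{T1}, the third term is an iterated extension of objects $V * P[i]$ with $i \geq m$. Therefore $\bL P^{(m)}$ is perfect, and the degrees of $\bL(C^{*m} * P)$ tend to $-\infty$ as $m$ grows. It follows that $\bL P$ is coherent.

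Let $P' \in \cA^c$ and consider the map \[\Hom(-, P') \rightarrow \Hom(\bL(-), \bL P').\] It is an isomorphism on $P^{(m)}$, by adjunction and Theorem \ref{End}. On $C^{*m} * P$, both sides lie in degrees at least $m - c'$, for a constant $c'$ independent of $m$. For the source this is Proposition \ref{Artin}, and for the target it holds because $\bL P$ and $\bL P'$ are bounded. Letting $m$ grow shows that the map is an isomorphism on $P$.

Tensoring with $k$ changes these bounds by at most one. So the same argument applies to $P \otimes k$ and $P' \otimes k$, and such objects generate $\cA_k$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
It remains to show that $\bL(\cA_k^c) = \Coh_{\Nilp}(\Loc_k)$. Both are thick subcategories closed under tensoring with representations.

Recall from \cite{AG} how singular support is defined. Since $\Loc^\square$ is a derived fiber of a map to $\check{G}$, the algebra $\Sym(\check{\frg}[-2])$ maps to its Hochschild cohomology. For coherent $\cF$, this makes $\Ext^*_{\Loc^\square}(\cF, \cF)$ a finitely generated module over $A_0 \otimes \Sym \check{\frg}$. Its support is the singular support of $\cF$.

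Choose homogeneous generators $\phi_1, \dots, \phi_l$ of $(\Sym \check{\frg}_\bQ)^{\check{G}}$. Generically they are defined over $\bZ'$, cut out the nilpotent cone over every $k$, and lift to $\check{G}$-equivariant Hochschild classes. So they give natural maps $\phi_j: \cF \rightarrow \cF[2 \deg \phi_j]$ on $\Coh(\Loc)$, compatible with tensoring by $V$ and with base change. Let $\kappa$ be the composite of the exact functors $\cone(\phi_j)$.

The $\phi_j$ act nilpotently on $\bL P_0$ over $\bQ$, and hence generically. So Proposition \ref{Generator} gives $\bL(\cA_k^c) \subset \Coh_{\Nilp}(\Loc_k)$.

For the converse, take $\cG$ as in Lemma \ref{CohGenerator}. Over $\bQ$, the object $\kappa \cG$ has nilpotent singular support, so it lies in $\langle V \otimes \bL P_0 \rangle$ by Theorem \ref{CharZero}. The same holds generically. Let $\cF \in \Coh_{\Nilp}(\Loc_k)$. By Lemma \ref{Nilpotent}, each $\phi_j$ acts nilpotently on $\cF$ and on the successive cones. An object lies in the thick subcategory generated by the cone of any nilpotent graded endomorphism. Therefore \[\cF \in \langle \kappa \cF \rangle \subset \langle V \otimes \kappa \cG_k \rangle \subset \bL(\cA_k^c).\] Passing to ind-completions proves the theorem. \qed

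\medskip

We used the following two lemmas about coherent sheaves.

\begin{lemma}\label{CohGenerator}
Generically there is an object $\cG \in \Coh(\Loc)$ such that, for every $k$, we have $\Coh(\Loc_k) = \langle V \otimes \cG_k \rangle$.
\end{lemma}
\begin{proof}
Over $\bQ$, external products generate $\Coh(\Loc \times \Loc)$ by \cite{DG13}. So their pullbacks along the smooth affine map from $(\Loc^\square \times \Loc^\square)/\check{G}$ generate as well. In particular the diagonal bimodule $A$ lies in $\langle \cG \boxtimes \cG' \rangle$ for some coherent $\cG$ and $\cG'$. The same holds generically, and hence over every $k$.

Let $\cF \in \Coh(\Loc_k)$. Apply the non-equivariant functor $\Hom_A(\cF^\vee, -)$ in the second variable. This shows that $\cF \in \langle \cG_k \otimes M \rangle$, where $M \coloneqq \Hom_A(\cF^\vee, \cG'_k)$ is a bounded below complex of representations. Write $M$ as a filtered colimit of finite dimensional complexes that are uniformly bounded below. Maps out of a coherent complex commute with such colimits. Therefore $\cF \in \langle V \otimes \cG_k \rangle$.
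\end{proof}

The next lemma is needed because $\check{G}_k$ is not linearly reductive.

\begin{lemma}\label{Nilpotent}
Generically, for every $k$, the $\phi_j$ act nilpotently on each object of $\Coh_{\Nilp}(\Loc_k)$.
\end{lemma}
\begin{proof}
By definition, a power of $\phi_j$ kills $M \coloneqq \Ext^*_{\Loc^\square}(\cF, \cF)$. In large characteristic, $A_0 \otimes \Sym \check{\frg}$ has a good filtration, so it has no higher $\check{G}$-cohomology \cite{Jan}. By cohomological finite generation \cite{TvdK}, $H^*(\check{G}, M)$ is finitely generated over the invariants of this ring. So it vanishes in large degrees. The spectral sequence from $H^*(\check{G}, M)$ to $\Ext^*_{\Loc}(\cF, \cF)$ thus has finitely many columns, and a higher power of $\phi_j$ kills its limit.
\end{proof}

\end{document}
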